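\documentclass[12pt]{article}
\usepackage[leqno]{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\cf{{\rm cf\,}}
\def\dist{{\rm dist}}
\def\cd{{\rm cd}}
\def\cc{\mathfrak c}
\def\A{{\cal A}}
\def\B{{\mathfrak B}}
\def\X{{\mathfrak X}}
\def\eps{\varepsilon}
\newenvironment{proof}{\noindent{\bf Proof.}}{\hfill$\square$\medskip}

\begin{document}

\title{INDECOMPOSABLE BANACH SPACES WHOSE DENSITY HAS COUNTABLE COFINALITY}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

We study real Banach spaces $X$ of infinite dimension and their bounded linear
operators. Such a space is indecomposable if it is not the direct sum of two
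closed subspaces of infinite dimension. Indecomposability is usually proved by
describing all operators modulo an ideal of unavoidable ones, and two kinds of
description are known. The first is
$$\mbox{every operator on $X$ is $cI+S$ with $c\in\mathbb R$ and $S$ strictly singular.}
\eqno(SCALAR)$$
It goes back to Gowers, Maurey \cite{GM}, whose space is even hereditarily
indecomposable. Hereditarily indecomposable spaces have density at most
$\cc=2^{\aleph_0}$, and this bound is attained; see Plichko, Yost \cite{PY} and
Argyros, Tolias \cite{AT}.

The second description concerns $X=C(K)$:
$$\mbox{every operator is a multiplication plus a weakly compact operator.}
\eqno(MULT)$$
It gives indecomposability if $K$ is connected; see Koszmider \cite{K1} and
Plebanek \cite{Pl}. Argyros asked whether the densities of indecomposable spaces
are bounded. Koszmider \cite{K2} obtained density $2^{\cc}$ by forcing. Assuming
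GCH, Koszmider, Shelah, \'Swi\c etek \cite{KSS} reached every density $\lambda$
with
$$\lambda=\mu^+\quad\mbox{and}\quad\cf\mu>\omega.\eqno(CARD)$$

This leaves the problem of which cardinals are densities of indecomposable spaces.
We are concerned with the case $\lambda>\cc$, $\cf\lambda=\omega$, where both
methods fail. The first stops at $\cc$, and every $C(K)$ of such a density
contains a complemented copy of $c_0$; see (\ref{3.1}). As far as we know, no
indecomposable space of density $\beth_\omega$, or of any other density of this
kind, has been found, even consistently.

\medskip

G\"obel, Shelah \cite{GS} met the same barrier for endomorphism rings of modules.
At cofinality $\omega$ a module is a countable union of smaller ones, and maps
chosen at the individual levels may add up to unwanted endomorphisms. Their way
around is to build an essentially rigid family in smaller, well behaved cardinals
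and to pass to its union. An endomorphism of the union is then a scalar plus a
small map on each member, and the scalar is common to all members. A covering
property of the index set is used to show that the remainder is small everywhere.

We follow this plan in Section 4. In part (A) we construct spaces $Z_k$ of
continuous functions, of smaller densities, which share a copy of $C(2^\omega)$.
Their union has no covering property, because a sequence can escape from all
finite sums of the $Z_k$. In part (B) we replace covering by a norm of
Gowers--Maurey type. It ties each escaping vector to partner vectors inside a
single $Z_k$. In part (C) we complete the union under this norm. Our main result,
proved in ZFC, is

\medskip

{\bf Theorem \ref{main}} {\it Let $\lambda>\cc$ be a cardinal with
$\cf\lambda=\omega$ and $\mu^{\aleph_0}<\lambda$ for all $\mu<\lambda$. Then there
is a Banach space of density $\lambda$ with {\rm (SCALAR)}. In particular it is
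indecomposable.}

\medskip

Hence $\aleph_\omega$, $\beth_\omega$ and all strong limit cardinals of cofinality
$\omega$ are densities of indecomposable spaces. Under the singular cardinals
hypothesis (SCH), and so under GCH, this holds for every cardinal of cofinality
$\omega$; see (\ref{cor}). If SCH fails, there may be cardinals $\lambda>\cc$ of
cofinality $\omega$ with $\mu<\lambda\le\mu^{\aleph_0}$ for some $\mu$. We do not
settle those.

\section{Definitions, tools and a motivating example}

An operator is strictly singular if it is not bounded below on any subspace of
infinite dimension. These operators form an ideal. If $X$ has (SCALAR) and
$P=cI+S$ is a projection, then $c^2=c$. So $P$ or $I-P$ is a strictly singular
projection and has finite rank. Thus $X$ is indecomposable.

We identify a set with its indicator function and use three standard facts.

\begin{enumerate}
\item[(F1)] The closed span $Z$ of a field of sets, in the supremum norm, is a
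space $C(K)$. An operator $T$ on $Z$ is weakly compact if and only if $Ta_n\to0$
for every disjoint sequence $(a_n)$ in the field \cite[VI.1]{DU}.
\item[(F2)] Weakly compact operators defined on a space $C(K)$ are strictly
singular \cite{Pe}. Their second adjoints are strictly singular too, since they
are weakly compact and $C(K)^{**}$ is again a space of continuous functions.
\item[(F3)] (Rosenthal's lemma \cite[I.4]{DU}.) If $t_{nm}\ge0$,
$\sup_n\sum_mt_{nm}<\infty$ and $\eps>0$, then there is an infinite
$I\subseteq\omega$ with $\sum_{m\in I\setminus\{n\}}t_{nm}<\eps$ for all $n\in I$.
\end{enumerate}

For stationary sets, elementary submodels, $\Delta$-systems and cardinal
arithmetic we refer to \cite{J}. The following notion is modelled on
\cite[Definition 4.3]{GS}.

\begin{definition}
Closed subspaces $Z_k$ $(k\ge1)$ of $X$ form an {\bf essentially rigid family} in
$X$ if for every operator $T$ on $X$ there is $c\in\mathbb R$ such that $T-cI$ is
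weakly compact on every $Z_k$.
\end{definition}

{\bf Example.} Information on the single $Z_k$ does not by itself control an
operator on their closed span. Let $X$ be the $\ell_2$-sum of the $Z_k$, and let
$R_k$ be a projection of rank one and norm one on $Z_k$. Then $\sum_kR_k$ has
finite rank on each $Z_1+\dots+Z_k$, but it is a projection onto a copy of
$\ell_2$. This is the counterpart of \cite[Proposition 3.3]{GS}. Part (B) below is
designed to exclude such sums.

\section{Spaces of continuous functions -- the obstruction}

The next observation is folklore. It shows that our space cannot be a $C(K)$.

\begin{proposition}\label{3.1}
If the density $\lambda$ of $C(K)$ is uncountable and $\cf\lambda=\omega$, then
$C(K)$ contains a complemented copy of $c_0$.
\end{proposition}

\begin{proof}
Choose an increasing sequence of closed unital subalgebras $A_n$ of density
$<\lambda$ with dense union. By the Stone--Weierstrass theorem there are points
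$p_n\ne q_n$ which $A_n$ does not separate. The measures
$\delta_{p_n}-\delta_{q_n}$ have norm $2$ and are weak$^*$ null. They lie in
$\ell_1(K)$, so by Schur's theorem they are not weakly null. Hence $C(K)$ is not a
Grothendieck space. For spaces $C(K)$ this is equivalent to the assertion
\cite{Sc}.
\end{proof}

\section{Realizing the scalars}

Fix regular cardinals $\kappa_1\le\kappa_2\le\dots$ with
$\kappa_k^{\aleph_0}=\kappa_k$. We construct a space of density $\sup_k\kappa_k$.

\subsection*{(A) The rigid family}

We adjoin unions of pieces of disjoint sequences along ladders, as in Shelah
\cite{S2} and in \cite{KSS}. Different sequences are kept apart by stationary
sets, as in \cite{S1}. The use of almost disjoint sets comes from Haydon \cite{H},
and (\ref{rigid}) is a form of the weak multiplier condition of \cite{K1}. We need
no prediction principle. Its role is taken by the bound on the size of the
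coordinates $s_{\tau,m}$ below.

We start with a diagonalization in the manner of Sierpi\'nski. Let $C$ be a
countable collection of subsets of $\omega$ and functions $\omega\to\omega$, and
let ${\cal E}\subseteq{\cal P}(\omega)$. Write $\langle C,{\cal E}\rangle$ for the
Boolean algebra generated by the finite sets, the sets in $C$, and the sets
$\varphi^{-1}[E]$, where $\varphi\in C$ and $E$ is finite or in ${\cal E}$.

\begin{lemma}\label{pattern}
There is an almost disjoint family $\A$ of $\cc$ infinite subsets of $\omega$ such
that, for every $C$, fewer than $\cc$ sets $A\in\A$ belong to
$\langle C,\A\setminus\{A\}\rangle$.
\end{lemma}

\begin{proof}
Fix an almost disjoint family ${\cal Q}$ of size $\cc$. Let ${\cal E}$ be finite
and $A\notin\langle C,{\cal E}\rangle$. We claim that
$A\in\langle C,{\cal E}\cup\{P\}\rangle$ for only countably many $P\in{\cal Q}$.

Otherwise one Boolean expression $t(P)$ in
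$\varphi_1^{-1}[P],\dots,\varphi_r^{-1}[P]$, with parameters from the countable
algebra $\langle C,{\cal E}\rangle$, equals $A$ for distinct
$P_0,\dots,P_{2r}\in{\cal Q}$. Let $F$ be a finite set containing their pairwise
intersections. Given $n$, each $\varphi_i(n)\notin F$ lies in at most one $P_l$.
So for at least $r+1$ indices $l$ we have $n\in t(P_l\cap F)$ if and only if
$n\in A$. Thus $A$ is the majority vote of the sets $t(P_l\cap F)$ and belongs to
$\langle C,{\cal E}\rangle$. This proves the claim.

List all $C$ as $C_\zeta$ $(\zeta<\cc)$. Choose distinct $A_\xi\in{\cal Q}$
$(\xi<\cc)$ such that, for $\zeta\le\xi$, $\beta<\xi$ and finite
${\cal E}\subseteq\{A_\gamma:\gamma<\xi\}$,
\begin{enumerate}
\item[(i)] $A_\xi\notin\langle C_\zeta,{\cal E}\rangle$;
\item[(ii)] if $A_\beta\in\langle C_\zeta,{\cal E}\cup\{A_\xi\}\rangle$, then
$A_\beta\in\langle C_\zeta,{\cal E}\rangle$.
\end{enumerate}
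By the claim each step excludes fewer than $\cc$ sets. Put
$\A=\{A_\xi:\xi<\cc\}$. Suppose $\xi\ge\zeta$ and
$A_\xi\in\langle C_\zeta,{\cal E}\rangle$ for a finite
${\cal E}\subseteq\A\setminus\{A_\xi\}$. By (ii) we can delete the members of
${\cal E}$ with index above $\xi$, starting with the largest. This contradicts (i).
\end{proof}

Split $\A$ into families $\A_{k,i}$ $(k\ge1,\ i<\omega_1)$ of size $\cc$. A
{\em task of level $k$} is a pair $\tau=(k,\alpha)$ with $\alpha<\kappa_k$, and
tasks are ordered lexicographically. Choose stationary sets
$S_\tau\subseteq\{\delta<\kappa_k:\cf\delta=\omega\}$ which are disjoint for
different tasks of the same level. For each $\delta$ of cofinality $\omega$ fix an
increasing sequence $\eta_\delta$ with supremum $\delta$.

Let $L$ be the Cantor set. A point $p$ of the set $\Omega$ consists of
$\ell(p)\in L$ and, for every $k$ and every task $\tau$ of level $k$, of
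$$b_\tau(p)\in\{0,1\}\quad\mbox{and}\quad s_{\tau,m}(p)\subseteq\kappa_k
\ \mbox{ with }\ |s_{\tau,m}(p)|\le m\quad(m<\omega).$$
Thus $\Omega=L\times\prod_k\Omega_k$, where $\Omega_k$ collects the coordinates of
level $k$. The {\em primitive sets} are the clopen subsets of $L$, viewed as
cylinders in $\Omega$, and the sets $B_\tau=\{p:b_\tau(p)=1\}$.

We proceed by recursion on $\tau=(k,\alpha)$. Let $\B_\tau$ be the field generated
by the clopen sets, all $B_\sigma$ of level $k$, and the generators of the earlier
tasks of level $k$. Assign to $\tau$ a disjoint sequence $(a^\tau_m)_m$ in
$\B_\tau$ and one of the families $\A_{k,i}$, which we call $\A_\tau$. The
{\em generators of $\tau$} are the sets
\begin{align*}
d(\tau,m,\xi)&=\{p:\xi\in s_{\tau,m}(p)\}&&(m<\omega,\ \xi<\kappa_k),\\
z(\tau,\delta,A)&=\bigcup_{m\in A}\big(a^\tau_m\setminus d(\tau,m,\eta_\delta(m))\big)
&&(\delta\in S_\tau,\ A\in\A_\tau).
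\end{align*}
Let $\B_k$ be the union of the fields $\B_\tau$ of level $k$. It has size
$\kappa_k=\kappa_k^{\aleph_0}$, and $\kappa_k$ is regular. So by the usual
bookkeeping we arrange that every disjoint sequence in $\B_k$ is assigned to some
task together with any given $\A_{k,i}$.

Let $\B$ be the field generated by all $\B_k$. Let $Z_k$ and $Z$ be the closed
spans of $\B_k$ and $\B$ in $\ell_\infty(\Omega)$. Then $Z_k$ has density
$\kappa_k$ and contains $Y=C(L)$, and its elements depend only on
$L\times\Omega_k$. By induction, every element of $Z$ depends only on $\ell$ and
on countably many {\em bits}, by which we mean the values $b_\tau$ and the truth
values of $\xi\in s_{\tau,m}$. Members of $\B_\tau$ do not depend on
$s_{\sigma,m}$ for $\sigma\ge\tau$.

We shall use the following way of eliminating a task.

\begin{enumerate}
\item[(E)] Let finitely many generators of $\tau$ be given, and let $\Delta$ be
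the set of the $\delta$ occurring in them. Let $m_0\ge|\Delta|$ exceed every $m$
for which some $d(\tau,m,\xi)$ is among them. Prescribe $s_{\tau,m}$ for $m<m_0$,
and require $s_{\tau,m}\supseteq\{\eta_\delta(m):\delta\in\Delta\}$ for $m\ge m_0$.
On the points which obey this, each given generator agrees with a member of
$\B_\tau$.
\end{enumerate}
Indeed, on these points each given $d$ is constant, and each given $z$ is a union
of some $a^\tau_m$ with $m<m_0$.

\begin{lemma}\label{open}
{\rm (a)} The projection to $L$ of a member of $\B$ is open.\\
{\rm (b)} If $x=\sum_kz_k$ is a finite sum with $z_k\in Z_k$, then
$\dist(z_k,Y)\le2\|x\|_\infty$.
\end{lemma}

\begin{proof}
Let finitely many sets $a\in\B$ and a point $p=(\ell,t)$ be given. We claim that
there is $t'$ such that each section $\{\ell':(\ell',t')\in a\}$ is clopen and
contains $\ell$ exactly when $p\in a$.

Express the sets by primitive sets and generators, and use induction on the
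largest task $\tau$ whose generators occur. If there is none, take $t'=t$.
Otherwise apply (E), with $m_0$ so large that $p\notin a^\tau_m$ for $m\ge m_0$,
and with the values $s_{\tau,m}(p)$ prescribed for $m<m_0$. Replacing
$s_{\tau,m}(p)$ by $\{\eta_\delta(m):\delta\in\Delta\}$ for $m\ge m_0$ does not
change which of the given sets contain $p$. Apply the induction hypothesis to the
sets supplied by (E), which do not depend on the $s_{\tau,m}$. Then give these
coordinates the values just described. The claim follows, and with it (a).

By the claim, a simple function $z\in Z_k$ has a section $z(\cdot,t')$ in $Y$.
Hence $\dist(z,Y)\le\sup|z(p)-z(p')|$, where $p$ and $p'$ differ only in
$\Omega_k$. By approximation this holds for all $z\in Z_k$. For such pairs
$z_k(p)-z_k(p')=x(p)-x(p')$, which gives (b).
\end{proof}

\begin{proposition}\label{rigid}
Let $T:Z_k\to Z$ be an operator and $(a_n)$ a disjoint sequence in $\B_k$. Then
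$\sup_{p\notin a_n}|Ta_n(p)|\to0$.
\end{proposition}

\begin{proof}
Suppose not. Passing to a subsequence and using (F3), we find $0<\eps<1$ and
points $p_n\notin\bigcup_ma_m$ with
$$|Ta_n(p_n)|>\eps\quad\mbox{and}\quad\sum_{m\ne n}|Ta_m(p_n)|<\eps/8.\eqno(1)$$
There is a countable set $u$ of tasks such that all $a_m$ and $Ta_m$ depend only
on $\ell$ and on the coordinates of tasks in $u$. We may assume
$b_\sigma(p_n)=0$ and $s_{\sigma,m}(p_n)=\emptyset$ for $\sigma\notin u$. Choose
$\tau$ of level $k$ with $(a^\tau_m)=(a_m)$ and $\A_\tau\ne\A_\sigma$ for all
$\sigma\in u$.

Take an elementary submodel $M$ of a large $H(\chi)$ which contains the
construction, $T$, $\tau$, $u$ and $(p_n)$, and has
$M\cap\kappa_k=\delta\in S_\tau$. Take a countable $N\prec M$ containing the same
objects and every $\eta_\delta(m)$. Put
$$c_m=a_m\setminus d(\tau,m,\eta_\delta(m))\in N,\qquad
z_A=z(\tau,\delta,A)=\bigcup_{m\in A}c_m\quad(A\in\A_\tau).$$
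Let $D$ be the closure of the set of ordinals in $N$. Then $D$ is countable and
$D\cap\kappa_k\subseteq\delta+1$. If $\gamma\notin D$ has cofinality $\omega$, then
$\eta_\gamma(m)\notin N$ for almost all $m$.

Call a task $\sigma$ {\em fixed} if $\sigma=\tau$, or if $\sigma\in N$ and
$\A_\sigma\ne\A_\tau$. All other tasks are {\em free}. The tasks in $u$ are fixed.

\smallskip
{\em Step 1: switches.} A {\em switch} $\pi$ consists of finitely many free tasks
$\sigma$, each with a number $m_\sigma$ and a set $\Delta_\sigma\subseteq S_\sigma$
of size at most $m_\sigma$. We require $\eta_\gamma(m)\notin N$ for
$\gamma\in\Delta_\sigma\setminus D$ and $m\ge m_\sigma$. The point $p_n^\pi$ arises
from $p_n$ by setting
$s_{\sigma,m}=\{\eta_\gamma(m):\gamma\in\Delta_\sigma\}$ for these $\sigma$ and all
$m\ge m_\sigma$. A switch {\em extends} $\pi$ if it contains the tasks of $\pi$,
with the same $m_\sigma$ and possibly larger $\Delta_\sigma$.

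The {\em visible part} $\rho$ of $\pi$ is obtained by discarding the tasks outside
$N$ and replacing $\Delta_\sigma$ by $\Delta_\sigma\cap D$. A function in $Z\cap N$
depends only on $\ell$ and on bits indexed in $N$. So it has the same value at
$p_n^\pi$ and at $p_n^\rho$.

There are only countably many visible parts, and each of them belongs to $M$. To
see the latter, note that a free $\sigma\in N$ has level $k$ and differs from
$\tau$. Thus $\delta\notin S_\sigma$ and $S_\sigma\cap D\subseteq\delta$.

Every point lies in at most $m$ of the sets $d(\tau,m,\xi)$ $(\xi<\kappa_k)$.
Hence $\sum_\xi|T(a_m\cap d(\tau,m,\xi))(p_n^\rho)|\le m\|T\|$. The set of those
$\xi$ which give a nonzero term for some $m$ and $n$ is therefore countable. It
belongs to $M$, so it is bounded below $\delta$. Consequently there is $m_\rho$
with
$$Tc_m(p_n^\rho)=Ta_m(p_n^\rho)=Ta_m(p_n)\quad\mbox{for all $n$ and all }m\ge m_\rho.
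\eqno(2)$$

\smallskip
{\em Step 2: eliminating the free tasks.} Fix an integer $R>8\|T\|/\eps$. For
$A\in\A_\tau$ choose a simple function $g_A$ with rational values and
$\|Tz_A-g_A\|_\infty<\eps/8$. Express it by primitive sets and generators. Apply
(E) to the largest free task $\sigma$ whose generators occur, prescribing empty
sets below a sufficiently large $m_\sigma$, and substitute. Repeat this, always
leaving the generators of fixed tasks as they are. The tasks treated decrease, so
the process stops.

We obtain a switch $\pi_A$ with $R|\Delta_\sigma|\le m_\sigma$ throughout. We also
obtain a rational simple function $g'_A$, built from primitive sets and generators
of fixed tasks, such that $g_A(p_n^\pi)=g'_A(p_n^\pi)$ whenever $\pi$ extends
$\pi_A$. For fixed $\sigma$ the sets $a^\sigma_m$ belong to $N$, and no switch
alters $s_{\sigma,m}$. So $g'_A(p_n^\pi)$ depends on $\pi$ only through its visible
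part. With $\rho$ the visible part of $\pi_A$, put
$$v_A(n)=g'_A(p_n^\rho),\qquad\beta_A(n)=\sum_{m\in A}Tc_m(p_n^\rho).$$

\smallskip
{\em Step 3: $v_A$ and $\beta_A$ are usually far apart.} There is a countable $C$
such that $\langle C,\A\setminus\A_\tau\rangle$ contains the trace
$\{n:p_n^\rho\in e\}$ for every visible part $\rho$ and every $e$ which is
primitive or a generator of a fixed task. We check this case by case.

The primitive sets and the sets $d$ have only countably many traces, because the
$p_n$ have only countably many nonzero bits. The generators $z$ of $\tau$ have
empty trace. Now let $e=z(\sigma,\gamma,A')$ with $\sigma\ne\tau$ fixed, so that
$A'\in\A\setminus\A_\tau$. Let $\varphi(n)$ be the $m$ with
$p_n^\rho\in a^\sigma_m$, and $\varphi(n)=0$ if there is none. The trace of $e$ is
the intersection of $\varphi^{-1}[A']$ with
$$\{n:\ p_n^\rho\in a^\sigma_{\varphi(n)}\mbox{ and }
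\eta_\gamma(\varphi(n))\notin s_{\sigma,\varphi(n)}(p_n)\}.$$
The function $\varphi$ depends only on $\sigma$ and $\rho$. As
$s_{\sigma,m}(p_n)\subseteq N$, the displayed set depends on $\gamma$ only through
$\{(m,\eta_\gamma(m)):\eta_\gamma(m)\in N\}$, which is finite unless $\gamma\in D$.
So countably many sets and functions suffice.

Add to $C$ the sets $\{n:|r-\sum_{m\in F}Tc_m(p_n^\rho)|>\eps/2\}$, for rational
$r$, finite $F$ and visible parts $\rho$. Suppose that
$|v_A(n)-\beta_A(n)|\le\eps/4$ for all $n$. By (1) and (2), for $n\ge m_\rho$,
$$n\in A\iff\Big|v_A(n)-\sum_{m\in A,\ m<m_\rho}Tc_m(p_n^\rho)\Big|>\eps/2.$$
Hence $A\in\langle C,\A\setminus\A_\tau\rangle$. By (\ref{pattern}) this happens
for fewer than $\cc$ sets $A\in\A_\tau$. So uncountably many $A\in\A_\tau$ satisfy
$|v_A(n)-\beta_A(n)|>\eps/4$ for some $n$.

\smallskip
{\em Step 4: the contradiction.} By counting and the $\Delta$-system lemma we find
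$R$ of these sets $A$ with the same $n$ and the same visible part $\rho$, such
that their switches $\pi_A$ give the same number $m_\sigma$ to any task which they
share. Since $R|\Delta_\sigma|\le m_\sigma$, the union of these switches is a
switch $\pi$. It extends each of them and has visible part $\rho$.

Put $\nu(x)=Tx(p_n^\pi)$. For each of the $R$ sets we have
$|\nu(z_A)-v_A(n)|<\eps/8$ and $\sum_{m\in A}\nu(c_m)=\beta_A(n)$. Therefore
$$\Big|\nu\Big(z_A\setminus\bigcup_{m<l}c_m\Big)\Big|>\eps/8$$
for all large $l$. As $\A$ is almost disjoint, these $R$ sets are disjoint for
large $l$. Thus $R\eps/8<\|\nu\|\le\|T\|$, contrary to the choice of $R$.
\end{proof}

\subsection*{(B) A norm across the levels}

We use a mixed Tsirelson norm \cite{Sl,AD} with the special sequences and rapidly
increasing sequences of \cite{GM}. Sums of separable spaces under such norms were
studied in \cite{AF,Zi}. There the coding can record the functionals themselves,
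up to approximation. Our summands are too large for that. Instead we couple each
functional with a second one, a device suggested by Argyros, Manoussakis
\cite{AM}, and we code only the position of the second.

Let $Q_k=Z_k/Y$, with $2^k$ times the quotient norm, and let $\X_0$ be the
algebraic direct sum of the $Q_k$. Supports and successive vectors refer to this
decomposition, and $P_k$ is the projection onto $Q_1\oplus\dots\oplus Q_k$.

The space $\bigoplus_{l<k}Q_l$ has at most $\kappa_k$ elements. Assign to its
elements $h$ distinct sets $B_{k,h}$ among the $B_\tau$ of level $k$. For nonempty
clopen $U\subseteq L$ define the {\em partner}
$$y_k(h,U)=2^{1-k}(B_{k,h}\cap U)\in Z_k.$$
Its image $\bar y_k(h,U)$ in $Q_k$ has norm at most $1$, as one sees by
subtracting $2^{-k}U$.

For every functional $f$ on $\bigoplus_{l<k}Q_l$ and every $\ell\in L$ we fix
$g=g_k(f,\ell)$ in the unit ball of $Q_k^*$ such that, for all $h$ and $U$,
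$$g(\bar y_k(h,U))=1_U(\ell)\cdot\max(-1,\min(f(h),1)).\eqno(3)$$
Such a $g$ exists. The functionals $z\mapsto2^{k-1}(z(\ell,t)-z(\ell,t'))$ belong
to this ball, and they realize every family of signs in place of the last factor.
The ball is convex and weak$^*$ compact, so it realizes every family of numbers in
$[-1,1]$.

Put $N_0=1$, and for $j\ge1$ put
$$w_j=2^{2^j},\qquad D_j=2N_{j-1}^{2^{j+1}},\qquad N_j=2w_j^2N_{j-1}D_j.$$
Let $L_0\subseteq L$ be countable and dense. Consider the sequences
$t=(j;k_1,\ell_1,\dots,k_r,\ell_r)$ with $j$ odd, $r\ge0$, $k_1<\dots<k_r$ and
$\ell_i\in L_0$, and put $k_0=0$. Choose an injection $\cd$ from these sequences
to the even numbers which increases when a sequence is extended and satisfies
$w_{\cd(t)}\ge2^r(k_r+1)N_j^2$.

Let $K$ be the smallest set of functionals on $\X_0$ which contains the unit balls
of all $Q_k^*$ and is closed under the following rules. A functional produced by a
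rule with index $j$ is said to have {\em type $j$}.

\begin{enumerate}
\item[(R1)] If $j$ is even, $d\le N_j$ and $f_1,\dots,f_d\in K$ are successive,
then $w_j^{-1}(f_1+\dots+f_d)\in K$.
\item[(R2)] Let $j$ be odd, $d=N_j/2$, $k_1<\dots<k_d$ and
$\ell_1,\dots,\ell_d\in L_0$. Let $f_r\in K$ have support in $(k_{r-1},k_r)$ and
type $\cd(j;k_1,\ell_1,\dots,k_{r-1},\ell_{r-1})$, and put
$g_r=g_{k_r}(f_r,\ell_r)$. Then $\pm w_j^{-1}E\sum_{r\le d}(f_r+g_r)\in K$ for
every interval $E$, where $E$ also denotes restriction to $E$.
\end{enumerate}

Let $\X$ be the completion of $\X_0$ under $\|x\|=\sup_{f\in K}f(x)$. By
induction, $K$ is symmetric and closed under restriction to intervals, and
restriction preserves types. A functional of type $j$ is $w_j^{-1}$ times a sum of
at most $N_j$ successive members of $K$, and its coordinates have norm at most
$1/w_j$. In particular $\X$ induces the given norm on $Q_k$, and interval
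projections have norm at most $1$. For even $j$ and successive $x_r$ we have
$$\|x_1+\dots+x_d\|\ge w_j^{-1}\sum_r\|x_r\|\qquad(d\le N_j).\eqno(4)$$

Successive vectors $h_1,\dots,h_d$ form a {\em $C$-sequence above $j$} if
$\|h_s\|\le C$ and there are $j<j_1<\dots<j_d$ such that every $f$ of type $i$
satisfies
$$|f(h_s)|\le C/w_i\ \mbox{ if }i<j_s,\qquad
|f(h_s)|\le2^{-s}C\ \mbox{ if }s<d\mbox{ and }i\ge j_{s+1}.$$
For an interval $I$ write $h_I=\sum_{s\in I}h_s$.

\begin{lemma}\label{ris}
Let $(h_s)$ be a $C$-sequence above $j$, and let $f$ have type $i$.
\begin{enumerate}
\item[{\rm (a)}] $|f(h_I)|\le C(2+|I|/w_i)$.
\item[{\rm (b)}] If $i<j$, then $|f(h_I)|\le w_i^{-1}(CN_i+\sum_r\|h_{I_r}\|)$ for
at most $N_i$ disjoint intervals $I_r\subseteq I$.
\item[{\rm (c)}] Suppose $\theta\ge w_j^{-2}$ and $|f'(h_I)|\le C(2+\theta|I|)$ for
all $I$ and all $f'$ of type $j$. Then $\|h_I\|\le C(D_j+\theta|I|)$ for all $I$.
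\end{enumerate}
\end{lemma}

\begin{proof}
(a) Each $s$ with $j_s>i$ contributes at most $C/w_i$. The last of the other
indices contributes at most $C$, and the earlier ones contribute at most $C$
together.

(b) Write $f=w_i^{-1}\sum_rf_r$. The range of a vector or functional is the least
interval containing its support. At most $N_i$ of the $h_s$ have a range which
meets the ranges of two $f_r$, and each of these contributes at most $C/w_i$. Let
$I_r$ consist of the $s\in I$ for which the range of $h_s$ meets that of $f_r$ and
of no other summand.

(c) We show by induction on $e$ that
$$\|h_I\|\le C\big(2N_{j-1}^e+\max(\theta,2^{-e})|I|\big)\quad\mbox{for all }I.$$
This is trivial for $e=0$. In the induction step, a functional in the unit ball of
some $Q_k^*$ gives at most $C$. Type $j$ is covered by the hypothesis and the
larger types by (a). For the smaller types use (b), the induction hypothesis and
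$w_i\ge4$. Finally take $e=2^{j+1}$.
\end{proof}

In the next two lemmas $S$ is an operator from $\X$ to a Banach space, and
$W\subseteq\X_0$ is a linear subspace of infinite dimension. We assume that
$\|Sx\|\ge\|x\|$ on $W$ and that each $SP_k$ is strictly singular on
$\overline W$. These assumptions pass to subspaces of $W$ of finite codimension.

\begin{lemma}\label{flat}
Given $j$, $k$ and $\eps>0$, there are $x\in W$, $h\in\X_0$ and $f\in K$, with $h$
and $f$ supported beyond $k$, such that
$$\|h\|\le2,\qquad f(x)\ge1/2,\qquad\|Sx-Sh\|<\eps,$$
and $|f'(h)|\le4/w_i$ for all $f'$ of type $i<j$.
\end{lemma}

\begin{proof}
Fix an even $j'>j$, and put $N=N_j$ and $e=2^{j'}+1$. Then $N^e\le N_{j'}$ and
$2^e>w_{j'}$. Let $\beta>0$ be small in terms of $N^e$, $\|S\|$ and $\eps$.

Choose unit vectors $x_n\in W$ with $\|SP_lx_n\|\le1/n$ for $l\le n$. We may
assume that $\lim_n\|(P_{l'}-P_l)x_n\|$ exists for all $l<l'$. There is $l_0\ge k$
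for which this limit is below $\beta$ when $l=l_0$ and $l'>l_0$ is arbitrary.
Otherwise, for every even $i$, some $x_n$ would have $N_i$ successive restrictions
of norm above $\beta/2$. This contradicts (4), since $N_i/w_i\to\infty$.

Now choose $x'_t$ $(1\le t\le N^e)$ among the $x_n$, and $l_0<l_1<\dots$, such
that
$$\|SP_{l_0}x'_t\|<\beta,\qquad\|(P_{l_{t-1}}-P_{l_0})x'_t\|<\beta,\qquad
P_{l_t}x'_t=x'_t.$$
The vectors $h_t=(I-P_{l_{t-1}})x'_t$ are successive, and
$\|Sx'_t-Sh_t\|\le\beta(1+\|S\|)$. So $\|h_t\|\ge1/(2\|S\|)$.

By James's blocking argument their span contains a vector
$h=N^{-1}(u_1+\dots+u_N)$ with successive $u_r$, $\|u_r\|\le2$ and $\|h\|\ge1$.
Indeed, otherwise induction on $i\le e$ shows that every sum of $N^i$ consecutive
vectors $h_t/\|h_t\|$ has norm at most $(N/2)^i$. For $i=e$ this contradicts (4).

Write $h=\sum_t\alpha_th_t$. Then $\|h\|\le2$ and $|\alpha_t|\le4\|S\|$. Put
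$x=\sum_t\alpha_tx'_t$, and take $f\in K$ supported beyond $l_0$ with $f(h)>3/4$.
For small $\beta$ we get $f(x)\ge1/2$ and $\|Sx-Sh\|<\eps$.

Finally let $f'=w_i^{-1}\sum_tf_t$ have type $i<j$. There are at most
$N+N_i\le2N$ pairs $(t,r)$ for which the ranges of $f_t$ and $u_r$ meet. Hence
$|f'(h)|\le4/w_i$.
\end{proof}

\begin{lemma}\label{exact}
Given an even $j$, and $k$ and $\eps>0$, there are $x\in W$, $h\in\X_0$ and $f$ of
type $j$, with $h$ and $f$ supported beyond $k$, such that
$$\|h\|\le1,\qquad f(x)\ge1/16,\qquad\|Sx-Sh\|<\eps.$$
Moreover all coordinates of $h$ have norm at most $1/w_j$, and
$|f'(h)|\le1/\min(w_i,w_j)$ for all $f'$ of type $i\ne j$.
\end{lemma}

\begin{proof}
Apply (\ref{flat}) $N_j$ times, with error $\eps/w_j$, to obtain triples
$(x_s,h_s,f_s)$. Choose $h_s$ and $f_s$ beyond $k$ and beyond the supports of all
earlier triples, and choose $x_s$ in the kernels of the earlier $f_t$. Let the
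indices $j_s>j$ used in (\ref{flat}) increase so fast that $(h_s)$ is a
$4$-sequence above $j$. This is possible because a functional of type $i$ has
coordinates of norm at most $1/w_i$. Put
$$x=\frac{w_j}{8N_j}\sum_sx_s,\qquad h=\frac{w_j}{8N_j}\sum_sh_s,\qquad
f=\frac1{w_j}\sum_sf_s.$$
The assertions on $f(x)$, on $Sx-Sh$ and on the coordinates are immediate. Parts
(a) and (c) of (\ref{ris}), with $\theta=1/w_j$, give
$\|h_I\|\le4(D_j+|I|/w_j)$. Hence $\|h\|\le1$. For types $i<j$, part (b) gives
$$|f'(h)|\le\frac{w_j}{2N_jw_i}\Big(N_i+N_iD_j+\frac{N_j}{w_j}\Big)\le\frac1{w_i}.$$
For types $i>j$, part (a) gives $|f'(h)|\le w_j/N_j+1/(2w_j)\le1/w_j$.
\end{proof}

The next proposition takes the place of the covering argument in \cite{GS}.

\begin{proposition}\label{cover}
Let $S$ be an operator from $\X$ to a Banach space such that
$$\inf_U\|S\bar y_k(h,U)\|=0\quad\mbox{for all $k$ and $h$.}\eqno(5)$$
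Let $W\subseteq\X_0$ be a linear subspace of infinite dimension such that every
$SP_k$ is strictly singular on $\overline W$. Then $S$ is not bounded below on $W$.
\end{proposition}

\begin{proof}
Otherwise we may assume $\|Sx\|\ge\|x\|$ on $W$. Fix an odd $j$ and put $d=N_j/2$.
For $r=1,\dots,d$ we make the following choices.

Put $j_r=\cd(j;k_1,\ell_1,\dots,k_{r-1},\ell_{r-1})$. Take $(x_r,h_r,f_r)$ from
(\ref{exact}) for $j_r$, $k_{r-1}$ and the error $1/(2d)$, with $x_r$ in the
kernels of all earlier $f_t$ and $g_t$. Take $k_r$ beyond the supports of $x_r$,
$h_r$ and $f_r$. By (5) choose $U_r$ such that $y_r=\bar y_{k_r}(h_r,U_r)$ has
$\|Sy_r\|<1/(2d)$. Choose $\ell_r\in U_r\cap L_0$, and put
$g_r=g_{k_r}(f_r,\ell_r)$.

The functional $w_j^{-1}\sum_r(f_r+g_r)$ belongs to $K$, so
$$\Big\|\sum_rx_r\Big\|\ge\frac d{16w_j}.\eqno(6)$$

The vectors $v_r=h_r-y_r$ form a $2$-sequence above $j$, with the indices $j_r$.
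For types $i<j_r$ this follows from (\ref{exact}) and $|f(y_r)|\le1/w_i$. For
types $i\ge j_{r+1}$ we have $|f(v_r)|\le k_r/w_{j_{r+1}}\le2^{-r}$.

Let $\phi=\pm w_j^{-1}E\sum_t(f'_t+g'_t)$ be any functional of type $j$. Denote
its data by $k'_t$, $\ell'_t$, and the type prescribed for $f'_t$ by $j'_t$. We
estimate $\phi(v_I)$. All $w_{j_r}$ and $w_{j'_t}$ are at least $N_j^2$. So
$|Ef'_t(y_r)|$ and $|Eg'_t(h_r)|$ are always at most $N_j^{-2}$. If $j'_t\ne j_r$,
then also $|Ef'_t(h_r)|\le N_j^{-2}$ by (\ref{exact}). In this case
$|Eg'_t(y_r)|\le N_j^{-2}$ as well, since this number is $0$ unless $k'_t=k_r$,
and then it is at most $|f'_t(h_r)|$ by (3). The terms considered so far add up to
at most $4d^2N_j^{-2}=1$.

It remains to consider $Ef'_t(h_r)-Eg'_t(y_r)$ when $j'_t=j_r$. As $\cd$ is
injective, this forces $t=r$ and $(k'_i,\ell'_i)=(k_i,\ell_i)$ for $i<r$. Let $r_0$
be the largest such $r$. For $r<r_0$ we have $k'_r=k_r$ and
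$\ell'_r=\ell_r\in U_r$, so (3) gives $g'_r(y_r)=f'_r(h_r)$. Hence the term
vanishes if $E$ contains $(k_{r-1},k_r]$ or is disjoint from it. At most three
terms survive, each of modulus at most $2$.

Altogether $|\phi(v_I)|\le7/w_j\le4$. Now (\ref{ris})(c), with $\theta=w_j^{-2}$,
gives $\|\sum_rv_r\|\le2(D_j+d/w_j^2)\le4d/w_j^2$. Together with (6) we obtain
$$\frac d{16w_j}\le\Big\|S\sum_rx_r\Big\|\le\Big\|S\sum_rv_r\Big\|+1
\le\frac{4d\|S\|}{w_j^2}+1.$$
This is false for large $j$.
\end{proof}

\subsection*{(C) The union}

Let $V=\sum_kZ_k\subseteq\ell_\infty(\Omega)$. By (\ref{open})(b) there is a well
defined map $q:V\to\X_0$ with $q(\sum_kz_k)=(z_k+Y)_k$. Let $X$ be the completion
of $V$ under
$$\|x\|=\max(\|x\|_\infty,\|qx\|).$$
The inclusion of $V$ and the map $q$ extend to operators $J:X\to Z$ and
$q:X\to\X$, and $\|x\|=\max(\|Jx\|,\|qx\|)$. On $Y$ the new norm is the supremum
norm, and on $Z_k$ it is equivalent to the supremum norm. So $X$ has density
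$\sup_k\kappa_k$.

\begin{lemma}\label{null}
If the finite subsums of a sequence $(x_n)$ in $X$ are bounded and $Jx_n\to0$,
then $x_n\to0$.
\end{lemma}

\begin{proof}
By (\ref{open})(b) each coordinate of $qx_n$ tends to $0$. If $qx_n\not\to0$, then
a subsequence is a summable perturbation of successive vectors whose norms are
bounded away from $0$. By (4) its finite subsums are unbounded.
\end{proof}

We need a lifting of $q$ with values in the bidual. Let $t_0\in\prod_k\Omega_k$ be
the point all of whose bits are $0$. For $x\in V$ the function $ex=x(\cdot,t_0)$
is bounded and Borel on $L$, so it defines an element of
$Y^{**}\subseteq X^{**}$. The map $e$ fixes $Y$. Hence $s(qx)=x-ex$ defines a
linear map $s:\X_0\to X^{**}$.

Every $u\in\X_0$ has a preimage $\sum_kz_k$ with
$\|z_k\|_\infty\le2^{1-k}\|u\|$. So $\|su\|\le4\|u\|$, and $s$ extends to $\X$.
From the definitions,
$$q^{**}s=I,\quad(I-sq)X\subseteq Y^{**},\quad sQ_k\subseteq Z_k^{**},\quad
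s\bar y_k(h,U)=y_k(h,U).\eqno(7)$$

\begin{proposition}\label{family}
For every operator $T$ on $X$ there is $c\in\mathbb R$ such that $T-cI$ is weakly
compact on each $Z_k$ and $S_c=(T-cI)^{**}s$ satisfies {\rm (5)}. In particular
the $Z_k$ form an essentially rigid family in $X$.
\end{proposition}

\begin{proof}
Put $F=JT$. Let $(a_n)$ be a disjoint sequence in $\B_k$, and let
$a'_n\subseteq a_n$ belong to $\B_k$. Applying (\ref{rigid}) to $(a'_n)$ and to
$(a_n\setminus a'_n)$, we get
$$\|Fa'_n-a'_n\cdot Fa_n\|_\infty\to0.\eqno(8)$$
Let $\Gamma$ be the set of all limits $\lim_nFU_n(p_n)$, where $(U_n)$ is a
disjoint sequence of clopen subsets of $L$ and $\ell(p_n)\in U_n$. It is not empty.

\smallskip
{\em If $c\in\Gamma$, then $S_c$ satisfies {\rm (5)}.} Let $U_n$ and $p_n$ witness
$c\in\Gamma$, and put $f_n=FU_n$. Suppose that two points $p,p'$ agree on
$L\times\Omega_l$. For $x\in V$, and hence for $x$ in the range of $J$, the
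difference $x(p)-x(p')$ does not change if we alter the common
$\Omega_l$-coordinate of the two points.

Fix a task $\tau$ of level $l$, and let $B$ be $B_\tau$ or its complement,
whichever contains $p$ and $p'$. By (8) and (\ref{rigid}),
$\|F(U_n\cap B)-B\cdot f_n\|_\infty\to0$. Changing $b_\tau$ in both points makes
$B\cdot f_n$ vanish at both. Therefore $f_n(p)-f_n(p')\to0$, uniformly in such
pairs. Using this for $l=1$ and for $l=2$, we see that it holds uniformly for all
pairs with $\ell(p)=\ell(p')$.

Approximate $f_n$ by a simple function and use (\ref{open})(a). This gives a
nonempty clopen set $U'_n\subseteq U_n$ such that over each point of $U'_n$ there
is some $p$ with $|f_n(p)-f_n(p_n)|<1/n$. It follows that
$\|U'_n\cdot(f_n-c)\|_\infty\to0$. By (8), $J(T-cI)(B_{k,h}\cap U'_n)\to0$ for all
$k$ and $h$. Now (\ref{null}) and (7) give (5).

\smallskip
{\em $\Gamma$ has only one element.} Let $c,c'\in\Gamma$ and $\eps>0$. On the span
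of a sequence of nonzero successive vectors each $P_k$ has finite rank. So by
(\ref{cover}) neither $S_c$ nor $S_{c'}$ is bounded below on such a span. Choose
successive unit vectors $u_n$ with $\sum_n\|S_cu_n\|<\eps$. Then choose a unit
vector $u$ in their span with $\|S_{c'}u\|<\eps$. By (7),
$$|c-c'|\le|c-c'|\,\|su\|=\|S_cu-S_{c'}u\|<2\eps.$$
Thus $\Gamma=\{c\}$.

\smallskip
{\em $T-cI$ is weakly compact on $Z_k$.} By (F1) and (\ref{null}) it suffices to
show $J(T-cI)a_n\to0$ for every disjoint sequence $(a_n)$ in $\B_k$. Suppose this
fails. By (\ref{rigid}), after passing to a subsequence, there are $\eps>0$ and
$p_n\in a_n$ with $|Fa_n(p_n)-c|>\eps$. By (\ref{open})(a) we may choose the $p_n$
with distinct $\ell(p_n)$. After passing to a further subsequence, these lie in
disjoint clopen sets $U_n$. By (8), both $Fa_n(p_n)$ and $FU_n(p_n)$ differ from
$F(a_n\cap U_n)(p_n)$ by a null sequence. So $\Gamma$ contains a number different
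from $c$, a contradiction.
\end{proof}

\begin{theorem}\label{main}
Let $\lambda>\cc$ be a cardinal with $\cf\lambda=\omega$ and
$\mu^{\aleph_0}<\lambda$ for all $\mu<\lambda$. Then there is a Banach space of
density $\lambda$ with {\rm (SCALAR)}. In particular it is indecomposable.
\end{theorem}

\begin{proof}
Choose increasing infinite cardinals $\mu_k<\lambda$ with supremum $\lambda$, and
put $\kappa_k=(\mu_k^{\aleph_0})^+$. These cardinals are regular, satisfy
$\kappa_k^{\aleph_0}=\kappa_k$, and have supremum $\lambda$. Let $X$ be the space
constructed from them.

Given an operator $T$ on $X$, take $c$ from (\ref{family}) and put $T'=T-cI$. By
(F2), $T'^{**}$ is strictly singular on $Y^{**}$ and on each $Z_k^{**}$. So by (7)
the operator $T'^{**}(I-sq)$ and all operators $S_cP_k$ are strictly singular.

Suppose that $S_c$ is bounded below on a subspace of $\X$ of infinite dimension. A
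small perturbation of a basic sequence then gives such a subspace inside $\X_0$,
contrary to (\ref{cover}). So $S_c$ is strictly singular, and so is
$T'=T'^{**}(I-sq)+S_cq$.
\end{proof}

\begin{corollary}\label{cor}
The cardinal $\aleph_\omega$ and every strong limit cardinal of cofinality
$\omega$, in particular $\beth_\omega$, is the density of an indecomposable Banach
space. Under SCH this holds for every cardinal of cofinality $\omega$.
\end{corollary}

\begin{proof}
For $\lambda\le\cc$ take a closed subspace of density $\lambda$ of the
hereditarily indecomposable space of density $\cc$ from \cite{AT}. For
$\lambda>\cc$ we check the hypothesis of (\ref{main}). It is clear for strong
limit cardinals. For $\aleph_\omega$ it follows from Hausdorff's formula
$\aleph_n^{\aleph_0}=\max(\aleph_n,\cc)$. Under SCH we have
$\mu^{\aleph_0}\le\max(\mu^+,\cc)$ for all infinite $\mu$; see
\cite[Theorem 5.22]{J}.
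\end{proof}

\begin{remark}
{\rm Theorem \ref{main} also holds over the complex field. An operator on the
complexification of $X$ has the form $T_1+iT_2$ with operators $T_1,T_2$ on $X$,
so it is a complex scalar plus a strictly singular operator.}
\end{remark}

\end{document}
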